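# Equivalences between cluster categories of positive braids

Claude

*Autonomous unpublished manuscript*

**Abstract.** A positive braid word $\beta$ defines an algebra $A_\beta$ of global dimension at most two and a cluster category $\mathcal C_\beta$, usually of wild type. We classify these categories. For prime words $\beta,\beta'$, we prove that $\mathcal C_\beta$ and $\mathcal C_{\beta'}$ are triangle equivalent if and only if $A_\beta$ and $A_{\beta'}$ are derived equivalent, if and only if the closure of $\beta'$ belongs to an explicit finite list of Conway mutants of the closure of $\beta$. When $\beta$ contains a full twist, the link itself is a complete invariant. As applications, we classify up to derived equivalence all linear Nakayama algebras and all incidence algebras of Young diagrams.

**Key words.** Cluster categories, derived equivalences, exceptional sequences, Nakayama algebras, positive braids.

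**Mathematics Subject Classification.** 16G20, 16E35, 13F60, 53D37, 57K10.

## 1. Introduction

The cluster category of a hereditary algebra was introduced in [BMRRT]. Zhu [Z] proved a Morita type theorem for it: two such cluster categories are triangle equivalent exactly when the algebras are derived equivalent. By Happel's work, this reduces their classification to that of acyclic quivers up to reflections. Amiot [Am] extended the construction to algebras of global dimension two, and there both steps break down. Cluster equivalence need not imply derived equivalence [AO1], and complete derived invariants are known mainly for tame classes, such as gentle algebras [Op].

We solve both problems for the algebras $A_\beta$ attached to positive braid words $\beta$. Their quivers with potential include those of the Grassmannians and of the unipotent cells of type $A$.

Our first aim is the classification itself (Theorem 5.2). The category $\mathcal C_\beta$ depends only on the link $L(\beta)$ obtained by closing $\beta$. Conversely, it determines $D^b(A_\beta)$, and it determines $L(\beta)$ up to two explicit kinds of Conway mutation, which preserve the category. For a fixed number of strands, almost all long words admit no such mutation. We do not assert that an arbitrary Conway mutation preserves the category.

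Our second aim is the derived classification of two families defined without reference to braids. For linear Nakayama algebras, special cases and families of equivalences are known; see [HS], [La], [LMR] and [Fo]. We attach a braid to every such algebra and obtain a complete, decidable criterion (Theorem 5.5). For Young diagrams, the incidence algebras are derived equivalent if and only if the associated Lorenz links are isotopic (Corollary 5.7).

The expectation that such quivers remember links goes back to [FPST]. The closest earlier result is due to Casals [Ca]: for a malleable divide of a plane curve singularity, the mutation class of the quiver determines the integral monodromy module. Baader, Lewark and Liechti [BLL] recover a prime positive braid link from its linking graph together with a plane embedding. Here we start from an abstract triangulated category and recover the monodromy as a mapping class. The tools are Seidel's Picard–Lefschetz theory [Se1] and the description of objects of Fukaya categories of surfaces by curves [HKK], [AS]. Curves are used to compare equivalences with mapping classes in [Op] and [AS], and to study exceptional sequences in [CHS].

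Section 2 introduces the algebras and the links. Section 3 relates exceptional sequences to open books. Section 4 reconstructs the fibre surface from intersection numbers. Section 5 contains the main theorem and its applications.

## 2. Basics on positive braids, their algebras and their links

The ground field is $\mathbb C$, and equivalences are linear. Links are oriented and lie in the oriented $S^3$. Unless stated otherwise, surfaces are compact, connected and oriented, with non-empty boundary, and maps between them preserve orientation.

A *curve* is a simple closed curve up to isotopy. We write $i(a,b)$ for the geometric intersection number and $\tau_a$ for the positive Dehn twist. If $i(a,b)=1$, then $\tau_a(b)=\tau_b^{-1}(a)$. We use the standard facts on curves in [FM].

Let $\beta$ be a word in $\sigma_1,\dots,\sigma_{n-1}$. Its *row* $i$ consists of the $k_i$ occurrences of $\sigma_i$. Keep only rows $i$ and $i+1$ and read the result cyclically. It has $2m_i$ *syllables*, that is, maximal runs of equal letters. We call $\beta$ *prime* if all $k_i\ge2$ and all $m_i\ge2$. Other words give split links, connected sums or stabilizations, and their algebras are products of algebras of prime words. We assume throughout that $\beta$ is prime.

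A *chord* $pq$ is a pair of letters in one row. It is a *brick* if the two letters are consecutive in that row. Chords in adjacent rows are *linked* if their four letters alternate in $\beta$.

The quiver $Q_\beta$ has the bricks as vertices. A *horizontal* arrow goes from each brick to the next one in its row. A *slanted* arrow joins any two linked bricks and points from the later to the earlier one. The slanted arrows between two adjacent rows form a directed zigzag path.

Two consecutive arrows of a zigzag are closed up by a horizontal path to an oriented cycle, called a *face*. Let $W_\beta$ be the sum of the faces. Filling in the faces gives a contractible $2$-complex, so any non-zero coefficients of the faces can be made equal to $1$ by rescaling arrows.

Call the second, fourth, $\dots$ arrow of each zigzag a *cut* arrow. Let $A_\beta$ be the algebra given by the remaining arrows, with relations $\partial_\rho W_\beta$ for the cut arrows $\rho$. The remaining arrows between two rows all point the same way. We can therefore order the bricks, row by row and from left to right within each row, so that all arrows of $A_\beta$ increase. Fix such an order.

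Gradings will be $\mathbb Z$-gradings with the vertex idempotents in degree zero. A grading of an algebra $B$ is *inner* if there are integers $z_u$ such that $e_uBe_v$ lies in degree $z_u-z_v$.

**Lemma 2.1.** *The relations of $A_\beta$ are minimal, its global dimension is at most two, and all its gradings are inner. The quiver with potential $(Q_\beta,W_\beta)$ is rigid and Jacobi-finite.*

**Proof.** Write paths from left to right. If the cut arrow $\rho$ is preceded by $a$ and followed by $a'$ in its zigzag, then
$$\partial_\rho W_\beta=ha+a'h'$$
with $h,h'$ horizontal. The second term is absent if $a'$ does not exist. Weight the slanted arrows by their positions in $\beta$, so that $ha$ is the leading term. The leading terms have no overlaps. Hence the relations form a Gröbner basis, they are minimal, and the global dimension is at most two [AG].

A path containing no leading term always passes to the next row by the first available arrow. Thus $\dim e_uA_\beta e_v\le1$, and the arrows are homogeneous in any grading. Both terms of a binomial relation are non-zero, so they have equal degree. These pairs of paths span the cycle space of the underlying graph. So the grading is inner.

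For the last assertion, add to the Dynkin diagram $A_{n-1}$ a vertex $0$, joined to every other vertex by a double edge. Inserting $s_0$ between consecutive letters of $\beta$ gives a reduced word in the resulting Coxeter group. Its quiver with potential is rigid and Jacobi-finite [BIRS, Section 6]. Up to signs and reversal of all arrows, $(Q_\beta,W_\beta)$ is its restriction to a full subquiver. Both properties pass to restrictions. $\square$

We define $\mathcal C_\beta$ to be Amiot's cluster category of $A_\beta$. By [Ke2, Theorem 6.12] it is also the cluster category of $(Q_\beta,W_\beta)$, and $A_\beta$ is $\tau_2$-finite. Completion makes no difference here, since the grading by cut arrows has finite-dimensional components and the Jacobian algebra is finite-dimensional.

We turn to the link. Let $\Sigma_i$ be the fibre surface of the torus link $T(2,k_i)$. It consists of a lower and an upper disc, joined by one band for each letter of row $i$. A rotation of $S^3$ induces the hyperelliptic involution $j_i$ of $\Sigma_i$, which exchanges the two discs.

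A chord $pq$ also denotes the curve through the bands $p$ and $q$. It is preserved by $j_i$. Two chords of one row meet once if they share exactly one letter. They are disjoint if their letters are distinct and do not alternate. We choose the reading direction of braids so that
$$\tau_{pq}(qr)=pr\qquad\text{for }p,q,r\text{ in this cyclic order in a row.}\tag{1}$$
The monodromy $h_i$ of $\Sigma_i$ is then the product of the twists along its bricks, written from left to right.

The $k_i$ cyclic intervals between the letters of row $i$ are its *gaps*. Each gap labels a boundary arc of each disc. Let $U_i$ be the set of gaps containing a letter $\sigma_{i+1}$, and $L_i$ the set of those containing a letter $\sigma_{i-1}$.

In the upper disc, thicken a star joining the centre to the arcs labelled by $U_i$. This gives a $2m_i$-gon $P_i^+$. Define $P_i^-$ in the lower disc in the same way, using $L_i$. The Seifert surface $\Sigma_\beta$ of $L(\beta)$ is the Murasugi sum of the $\Sigma_i$, in which $P_i^+$ is glued to $P_{i+1}^-$.

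It is a fibre surface, and its monodromy is the product of the $h_i$ [St], [Ga]. Since $h_i$ and $h_l$ commute for $|i-l|\ge2$, all orders of the factors give conjugate products. For chords $x,y$ in different rows,
$$i(x,y)=1\text{ if they are linked},\qquad i(x,y)=0\text{ otherwise.}\tag{2}$$

**Definition 2.2.** A *variant* of $\Sigma_\beta$ is a Murasugi sum obtained by making any of the following changes.

1. Replace $P_i^+$ by its image under a homeomorphism of $\Sigma_i$ isotopic to the identity or to $j_i$, provided that the image is disjoint from $P_i^-$. The isotopy may move the boundary.
2. If $m_i=2$, compose the gluing map with the half-turn of the square.

A variant is again a fibre surface in $S^3$, with monodromy $\prod h_i$. Its boundary is called a *variant of $\beta$*.

In every variant the bricks form a basis of integral homology, and (2) holds. For the half-turn, note that when $m_i=2$ two chords are linked exactly when both cross the square.

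Call row $i$, with $1<i<n-1$, *separable* if there are two gaps $g\ne g'$ such that $U_i$ lies in one of the closed cyclic intervals bounded by them and $L_i$ lies in the other. Draw the arc from $g$ to $g'$ in both discs, and push $P_i^+$ and $P_i^-$ to their respective sides of it. Then $j_i(P_i^+)$ misses $P_i^-$. Replacing $P_i^+$ by $j_i(P_i^+)$ is called a *fold*.

**Lemma 2.3.** *Every variant is obtained by folds at separable rows and half-turns of squares. These operations are Conway mutations of the link. If $\beta$ contains $(\sigma_1\cdots\sigma_{n-1})^3$ as a subword, not necessarily contiguous, then $L(\beta)$ is its only variant.*

**Proof.** A system of disjoint essential arcs is determined by the isotopy classes of its members, up to reordering parallel arcs. Apply this to the interior sides of the two polygons in $\Sigma_i$. Their joint position is determined by their separate isotopy classes, unless they are parallel squares. In that case $U_i=L_i$, and the two positions are the two folds, up to half-turns.

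Suppose that a polygon isotopic to $j_i(P_i^+)$ misses $P_i^-$. Lift both to the universal cover, starting from one lift of the lower disc. We get disjoint discs touching the boundary lines labelled by $U_i$ and by $L_i$. So the row is separable, and the position is a fold. This proves the first assertion.

For a fold, take the sphere formed by the two discs which bound the braid axis and pass through $g$ and $g'$. Perform the Murasugi sums in small neighbourhoods of the polygons. The sphere meets the link in four points, and the fold applies the rotation $j_i$ to the ball containing $P_i^+$. For a half-turn, use the sphere along which the plumbing is performed.

Finally, the given subword forces $m_i\ge3$. For $1<i<n-1$, its three letters $\sigma_i$ divide the gaps into three intervals, each meeting both $U_i$ and $L_i$. One interval contains neither $g$ nor $g'$. So no row is separable. $\square$

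## 3. Exceptional sequences and open books

A *curve basis* on a surface $\Sigma$ is a sequence $V=(V_1,\dots,V_\mu)$ of curves whose classes form a basis of $H_1(\Sigma;\mathbb Z)$. Its *open book* is $(\Sigma,h_V)$, where $h_V=\tau_{V_1}\cdots\tau_{V_\mu}$ is taken relative to the boundary.

Choose a Liouville form making the $V_s$ exact, and a line field for which they can be graded. Let $\mathcal F(\Sigma)$ be the derived Fukaya category. Let $\mathcal A(V)$ be the directed $A_\infty$-category on $V$, and $\mathcal D(V)$ its derived category [Se1]. The $V_s$ form a full exceptional sequence in $\mathcal D(V)$, and there is a triangle functor $\iota:\mathcal D(V)\to\mathcal F(\Sigma)$.

Our convention is that $\operatorname{Hom}^*(E',E)=0$ for an exceptional pair $(E,E')$. We write $L_XY$ for the cone of the evaluation $\operatorname{Hom}^*(X,Y)\otimes X\to Y$. A *curve object* is an exact curve with brane data and a local system of rank one. We use four known facts. The first two also hold in the $\mathbb Z/2$-graded category, where no line field is needed.

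- **(F1)** For curve objects $X,Y$ on non-isotopic curves $a,b$, one has $\dim\operatorname{Hom}^*(X,Y)=i(a,b)$. This is the usual computation of Floer cohomology in minimal position.
- **(F2)** For curve objects $X,Y$ on $a,b$, the object $L_XY$ is a curve object on $\tau_a(b)$. See [Se1, Corollary 17.17], and [MW] for local systems.
- **(F3)** An object of $\mathcal F(\Sigma)$ with graded endomorphism algebra $H^*(S^1)$ is a curve object. See [HKK, Theorem 4.3] and the case of surfaces with boundary in [AS].
- **(F4)** For $E,E'\in\mathcal D(V)$ there is a long exact sequence
$$\cdots\to\operatorname{Hom}^r(E,E')\xrightarrow{\ \iota\ }\operatorname{Hom}^r(\iota E,\iota E')\to\operatorname{Hom}^{1-r}(E',E)^\vee\to\cdots.$$
 It comes from the exact sequence of bimodules in [Se2, Propositions 2.1 and 3.1].

**Proposition 3.1.** *For each exceptional $E\in\mathcal D(V)$, the object $\iota E$ is a curve object on a unique curve $c(E)$.*

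*(a) If $(E,E')$ is an exceptional pair, then*
$$i(c(E),c(E'))=\dim\operatorname{Hom}^*(E,E'),\qquad c(L_EE')=\tau_{c(E)}(c(E')).$$

*(b) If $(E_1,\dots,E_\mu)$ is a full exceptional sequence, then the $c(E_s)$ form a basis of $H_1(\Sigma;\mathbb F_2)$, and*
$$\tau_{c(E_1)}\cdots\tau_{c(E_\mu)}=h_V.$$

In (b), the sequence is not assumed to be obtained from $V$ by mutations.

**Proof.** Existence of $c(E)$ follows from (F4) and (F3).

Attach to $\Sigma$, along its whole boundary, a connected surface of genus at least three with one further boundary circle. Call the result $\widehat\Sigma$, and work in its $\mathbb Z/2$-graded Fukaya category. Given two distinct non-separating curves in $\widehat\Sigma$, some third one meets exactly one of them. By (F1), a curve object therefore determines its curve.

The group $H_1(\Sigma;\mathbb F_2)$ embeds in $H_1(\widehat\Sigma;\mathbb F_2)$, whose intersection form is non-degenerate. For a curve object $Y$, the parity of $\dim\operatorname{Hom}^*(Y,-)$ is additive on triangles. Hence the isomorphism
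$$K_0(\mathcal D(V))\otimes\mathbb F_2\to H_1(\Sigma;\mathbb F_2),\qquad [V_s]\mapsto[V_s],$$
sends $[E]$ to $[c(E)]$. This gives the first assertion of (b). The Euler form shows that the members of an exceptional pair have distinct classes modulo two. Their curves are therefore distinct, and (a) follows from (F4), (F1) and (F2).

Put $X_s=\iota E_s$, and let $Y$ be a curve object of $\widehat\Sigma$. Since $\mathcal A(V)$ is directed, the module $\operatorname{hom}(\iota-,Y)$ is represented by a $\mathbb Z/2$-graded twisted complex $M$ over $\mathcal A(V)$. Let $\varepsilon:\iota M\to Y$ be the counit. Set
$$M_\mu=M,\quad Y_\mu=Y,\quad M_{s-1}=L_{E_s}M_s,\quad Y_{s-1}=L_{X_s}Y_s.$$

We construct maps $\varepsilon_s:\iota M_s\to Y_s$ which have the same cone as $\varepsilon$ and induce isomorphisms
$$\operatorname{Hom}^*(E_t,M_s)\cong\operatorname{Hom}^*(X_t,Y_s)\qquad(t\le s).$$
Start with $\varepsilon_\mu=\varepsilon$. Given $\varepsilon_s$, the evaluation defining $Y_{s-1}$ is the composite of $\varepsilon_s$ with the image of the evaluation defining $M_{s-1}$. The octahedral axiom gives $\varepsilon_{s-1}$ with the same cone. For $t<s$, (F4) gives $\operatorname{Hom}^*(E_t,E_s)\cong\operatorname{Hom}^*(X_t,X_s)$, and the five lemma gives the required isomorphisms.

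The sequence is full, so $M_0=0$. Thus $L_{X_1}\cdots L_{X_\mu}Y\cong\operatorname{Cone}(\varepsilon)$, which is independent of the sequence. By (F2), the mapping class
$$g=h_V^{-1}\tau_{c(E_1)}\cdots\tau_{c(E_\mu)}$$
fixes every non-separating curve of $\widehat\Sigma$.

Cap off $\widehat\Sigma$ by a disc. Then $g$ becomes central in the mapping class group of a closed surface of genus at least three, and is therefore trivial there. The mapping class group of $\Sigma$ embeds in this group [FM, Theorem 3.18]. Hence $g=1$. $\square$

The next statement combines known results of symplectic topology.

**Proposition 3.2.** *If two curve bases $V,V'$ have isomorphic open books, and these are open books of $S^3$, then $\mathcal D(V)\simeq\mathcal D(V')$.*

**Proof.** Let $X_V$ be the completed total space of the Lefschetz fibration with fibre $\Sigma$ and vanishing cycles $V$. It is a Weinstein $4$-manifold, and its contact boundary is supported by $(\Sigma,h_V)$. Take a page as a stop. The thimbles form a full exceptional sequence in the partially wrapped Fukaya category [GPS, Corollary 1.17 and its proof], and their $A_\infty$-category is $\mathcal A(V)$ [Se1, Section 18]. So this category has derived category $\mathcal D(V)$.

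An isomorphism of open books gives a contactomorphism of the boundaries [Gi]. It matches the pages up to a deformation of Liouville hypersurfaces, which does not change the category [GPS].

The contact structure is fillable, so it is the standard one on $S^3$ [El]. By the theorem of Gromov and McDuff [MS, Theorem 9.4.2], an exact symplectic $4$-manifold identified with $\mathbb C^2$ at infinity is symplectomorphic to $\mathbb C^2$, by a map agreeing with the given identification outside a compact set. Our contactomorphism therefore extends to a symplectomorphism $X_V\to X_{V'}$.

Since $H^1_c(\mathbb C^2)=0$, this is an isomorphism of Liouville manifolds. Grading and orientation data on $\mathbb C^2$ are unique up to homotopy. Hence the two partially wrapped categories are equivalent. $\square$

**Proposition 3.3.** *Let $V$ be the sequence of bricks on a variant of $\Sigma_\beta$, in the order fixed in Section 2. Then $\mathcal D(V)\simeq D^b(A_\beta)$.*

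**Proof.** Take a minimal model of $\mathcal A(V)$. Apart from identities, it has one basis morphism for each arrow of $A_\beta$, and one morphism $\rho^\vee$ opposite to each cut arrow $\rho$.

Consider a face with horizontal path $v_0\to\cdots\to v_r$ and remaining vertex $b$. The object $L_{v_0}\cdots L_{v_{r-1}}v_r$ is a twisted complex on this path. By (1), its curve is the chord from the start of $v_0$ to the end of $v_r$, which is not linked with $b$. By Proposition 3.1(a), the morphism complex between this object and $b$ is acyclic. That complex has two generators, coming from $v_0$ and $v_r$. Hence the $A_\infty$-product of the non-cut arrows of the face is a non-zero multiple of the corresponding $\rho^\vee$.

Assign the number $\deg a-1$ to each non-cut arrow $a$, and $2-\deg\rho^\vee$ to each cut arrow $\rho$. These numbers sum to zero around each face, so they form a coboundary. After shifting objects, every $a$ has degree one and every $\rho^\vee$ has degree two.

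For degree reasons, a non-zero product of non-identity morphisms now has arrows of $A_\beta$ as inputs and some $\rho^\vee$ as output. The only paths parallel to $\rho^\vee$ are those occurring in $\partial_\rho W_\beta$. So the face products are the only products, and we may rescale their coefficients freely.

By Lemma 2.1, the Yoneda $A_\infty$-algebra of the simple $A_\beta$-modules has the same description, since its products on $\operatorname{Ext}^1$ are dual to the relations. Its derived category is $D^b(A_\beta)$ [Ke1]. $\square$

## 4. Reconstruction of the fibre surface

In this section homology has coefficients in $\mathbb F_2$. Call a subsurface $N\subset\Sigma$ *injective* if $H_1(N)\to H_1(\Sigma)$ is injective. Such an $N$ has no complementary disc, since otherwise $\Sigma$ would contain a closed surface. If the map is bijective, an Euler characteristic count shows that $\Sigma$ is $N$ with collars attached. A family of curves is *connected* if its intersection graph is connected.

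**Lemma 4.1.** *Let $\varphi:N\to N'$ be a homeomorphism between injective subsurfaces of $\Sigma$ and $\Sigma'$. Let $z_1,\dots,z_{d-1},u$ be a connected family of curves forming a basis of $H_1(N)$, where $d\ge2$ and the $z_s$ alone are also connected. Let $v$ be a curve in $\Sigma$ with*
$$[v]\notin H_1(N),\qquad i(v,z_s)=0\ \text{ for all }s,\qquad i(v,u)=1.$$
*Let $v'\subset\Sigma'$ satisfy the same conditions for $N'$, $\varphi(z_s)$ and $\varphi(u)$. After isotopies, $\varphi$ extends to a homeomorphism between injective subsurfaces of first Betti number $d+1$ which takes $v$ to $v'$.*

**Proof.** Put all curves and $\partial N$ in minimal position. Then $v\cap N$ is a union of essential arcs.

A connected family of $r$ independent curves in $N$ fills a subsurface of first Betti number at least $r$. Its complement in $N$ has no disc components and has Euler characteristic at least $r-d$.

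Apply this to $z_1,\dots,z_{d-1},u$. The complement consists of annuli, so every essential arc meets this family. Thus $v\cap N$ is a single arc $\alpha$, which misses the $z_s$ and crosses $u$ once.

We claim that these properties determine $\alpha$, up to isotopy with its ends moving on $\partial N$. Apply the count to the $z_s$. All complementary components are annuli, except possibly one of Euler characteristic $-1$. This component must contain $\alpha$. It borders both $\partial N$ and the filled subsurface, so it is a pair of pants.

If one of its boundary circles lies on $\partial N$, it contains only one essential arc with ends on $\partial N$. If two do, it contains three. Two of the three return to the same circle and separate $N$, so they cannot cross $u$ once. This proves the claim.

We may therefore assume that $\varphi(\alpha)=v'\cap N'$. Attach bands along the remaining parts of $v$ and $v'$, and extend $\varphi$ over them. The enlarged subsurfaces are injective by the assumptions on $[v]$ and $[v']$. $\square$

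**Proposition 4.2.** *Let $\varphi_i:\Sigma_i\to\Sigma$ be embeddings. Suppose that the images of the bricks form a basis of $H_1(\Sigma)$ and that the images of the chords satisfy (2). Then there is a homeomorphism from a variant of $\Sigma_\beta$ onto $\Sigma$ taking each brick to its given image.*

**Proof.** (I) We first treat two adjacent rows $i,i+1$. We claim that the Murasugi sum of $\Sigma_i$ and $\Sigma_{i+1}$, possibly with a half-turn when $m_i=2$, embeds in $\Sigma$ so that every chord goes to its given image.

Suppose $m_i=2$. Rotate the two-row word so that it has four syllables. Its bricks form two chains, which meet each other in exactly one point. Their regular neighbourhood is a plumbing of $\Sigma_i$ and $\Sigma_{i+1}$ along a square. On each chain there are at most two possible positions for the point, and the hyperelliptic involution exchanges them. This proves the claim in this case.

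Suppose $m=m_i\ge3$. Choose one letter in each syllable, say $p_1,\dots,p_{2m}$ in cyclic order. Put
$$u_s=p_sp_{s+2}\quad(1\le s\le 2m-2),\qquad w_s=\tau_{u_{s-2}}^{-1}(u_{s-1})\quad(3\le s\le 2m-2).$$
The following computations hold both in the Murasugi sum and in $\Sigma$.

The curves $u_s,u_t$ meet once if $|s-t|\in\{1,2\}$, and are disjoint otherwise. By (1), $\tau_{u_{s-2}}(u_s)=p_{s-2}p_{s+2}$, which is not linked with $u_{s-1}$. Hence $i(w_s,u_s)=0$. Moreover,
$$i(u_1,w_4)=i(u_1,\tau_{u_3}(u_2))=i(\tau_{u_1}(u_3),u_2)=0.$$

Thus $u_1,u_4,w_4$ are disjoint, and each meets $u_2$ once. Such a configuration has a unique regular neighbourhood: orient $u_2$ so that the three points come in the given cyclic order. We obtain a homeomorphism of injective subsurfaces matching $u_1,\dots,u_4$.

For $s\ge5$, extend it over $v=u_s$ by Lemma 4.1, taking $u=u_{s-2}$ and the family $u_1,\dots,u_{s-3},w_s$. This family is connected, because $[w_s]=[u_{s-2}]+[u_{s-1}]$ has odd intersection with $u_{s-4}$. By (1), all chords between chosen letters are now matched.

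Add the remaining letters one at a time. For a new letter $p$, let $p'$ be a nearest chosen letter in its syllable. Apply Lemma 4.1 with $v=pp'$. For the $z_s$, take the bricks of the chosen subword with $p'$ deleted. For $u$, take a chord from $p'$ to another chosen letter of its row. The $z_s$ miss $v$. They are connected, because this subword still has at least four cyclic syllables. Again (1) shows that all the new chords are matched.

At the end, our subsurface carries all the homology of the Murasugi sum. This proves the claim.

(II) Put $N_i=\varphi_i(\Sigma_i)$. For $i\ne l$, no component of $\partial N_i$ is isotopic to a component of $\partial N_l$. Indeed, its class would lie in $H_1(N_i)\cap H_1(N_l)=0$. Both subsurfaces would then have connected boundary, so they would be isotopic or together form a closed surface. Neither is possible.

Isotope the $N_i$ so that their boundaries are pairwise in minimal position. For two multicurves without a common component, this position is unique up to ambient isotopy.

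If $|i-l|\ge2$, the two chains of bricks are disjoint, so $N_i\cap N_l=\emptyset$. For adjacent rows, the position found in (I) has no bigons. Indeed, the common polygon and its complements in the two summands each have at least four corners, and no outer region is a disc. So adjacent subsurfaces are in that position.

An interior $N_i$ receives two identifications with $\Sigma_i$, one from each adjacent pair. Their difference preserves every curve of the chain of bricks. It preserves the orientations of all these curves or reverses all of them. By the Alexander method, it is isotopic to the identity or to $j_i$.

Hence $\bigcup N_i$ is a variant of $\Sigma_\beta$. It carries a basis of $H_1(\Sigma)$, so it equals $\Sigma$ up to collars. $\square$

**Theorem 4.3.** *Let $V$ be any curve basis. Then $\mathcal D(V)\simeq D^b(A_\beta)$ if and only if the open book of $V$ is that of a variant of $\beta$.*

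**Proof.** Sufficiency follows from Propositions 3.2 and 3.3.

For necessity, identify $D^b(A_\beta)$ with the category of the bricks on $\Sigma_\beta$, and let $\Phi$ be an equivalence from it to $\mathcal D(V)$. By Proposition 3.1(a), the curves $c(\Phi b)$, for the bricks $b$ of row $i$, form a chain. So there is an embedding $\varphi_i:\Sigma_i\to\Sigma$ with $\varphi_i(b)=c(\Phi b)$.

If a chord $x$ of row $i$ spans the bricks $b_s,\dots,b_t$, put $E_x=L_{b_s}\cdots L_{b_{t-1}}b_t$. By (1) and Proposition 3.1(a),
$$c(E_x)=x,\qquad c(\Phi E_x)=\varphi_i(x).$$
For chords $x,y$ in different rows, $E_x$ and $E_y$ form an exceptional pair in one of the two orders. Their images therefore have the same intersection number as $x$ and $y$, so (2) holds in $\Sigma$.

By Proposition 3.1(b), the images of the bricks form a homology basis. Proposition 4.2 identifies $\Sigma$ with a variant. By Proposition 3.1(b) again, $h_V$ is the product of the twists along its bricks, which is its monodromy. $\square$

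## 5. Equivalences between cluster categories

Let $A$ be a $\tau_2$-finite algebra of global dimension at most two. Put $F=\mathbb S^{-1}[2]$, where $\mathbb S$ is the Serre functor of $D^b(A)$, and let $\pi:D^b(A)\to\mathcal C_A$ be the canonical functor.

The object $\pi A$ is cluster-tilting, and its endomorphism algebra
$$\widetilde A=\bigoplus_m\operatorname{Hom}(A,F^mA)$$
is the tensor algebra of $\operatorname{Ext}^2_A(A^\vee,A)$ over $A$ [Am]. Its quiver is obtained from that of $A$ by adding one *new* arrow, of degree one, opposite to each minimal relation.

We use two results of Amiot and Oppermann.

- Every cluster-tilting object of $\mathcal C_A$ has the form $\pi T$, and $\operatorname{add}\{F^mT\mid m\in\mathbb Z\}$ is cluster-tilting in $D^b(A)$ ([AO2, Theorem 5.4], [AO1, Proposition 3.1]).
- If, in addition, $\bigoplus_m\operatorname{Hom}(T,F^mT)\cong\widetilde B$ as graded algebras, with $B$ another $\tau_2$-finite algebra of global dimension at most two, then $D^b(A)\simeq D^b(B)$ ([AO1, Theorem 3.5]).

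The issue is thus the comparison of two gradings; see also [P].

**Proposition 5.1.** *Let $A,B$ be basic $\tau_2$-finite algebras of global dimension at most two, and suppose that all gradings of $B$ are inner. If $\mathcal C_A$ and $\mathcal C_B$ are triangle equivalent, then $A$ and $B$ are derived equivalent.*

**Proof.** Write the image of $\pi B$ in $\mathcal C_A$ as $\pi T$, with $T=\bigoplus T_u$. Besides its tensor grading $d_0$, the algebra
$$\widetilde B\cong\bigoplus_m\operatorname{Hom}(T,F^mT)$$
has the grading $d$ given by $m$. Both are cocharacters of the algebraic group of automorphisms fixing the vertex idempotents. Maximal tori are conjugate, so after changing the isomorphism we may assume that they commute.

Then $d$ restricts to a grading of $B$, which is inner. Replacing each $T_u$ by a suitable $F^{z_u}T_u$, we may assume that $d$ vanishes on $B$. Choose the arrows homogeneous for both gradings. It remains to show that the new arrows have $d$-degree one.

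In $\mathcal U=\operatorname{add}\{F^mT\}$ there is an Auslander–Reiten $4$-angle [IY, Theorem 3.10]
$$F^{-1}T_u\longrightarrow X_1\longrightarrow X_0\longrightarrow T_u.$$
Its first map is a source map. So the multiplicity of $T_v$ in $X_1$ is the number of arrows $T_u\to T_v$ of $d$-degree one, and all such arrows are new.

Its other maps give the beginning of a projective resolution of the simple $\mathcal U$-module at $T_u$. This multiplicity is therefore at least the dimension of the $d$-degree zero part of $\operatorname{Tor}_2^{\widetilde B}(S_u,S_v)$.

As $B$ is a graded retract of $\widetilde B$, that space contains $\operatorname{Tor}_2^B(S_u,S_v)$. The dimension of the latter is the number of all new arrows $T_u\to T_v$. Hence every new arrow has $d$-degree one, and $d=d_0$. $\square$

**Theorem 5.2.** *For prime positive braid words $\beta,\beta'$, the following are equivalent.*

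*(a) The cluster categories $\mathcal C_\beta$ and $\mathcal C_{\beta'}$ are triangle equivalent.*

*(b) The algebras $A_\beta$ and $A_{\beta'}$ are derived equivalent.*

*(c) The link $L(\beta')$ is isotopic to a variant of $\beta$.*

*In particular, isotopic links have equivalent cluster categories, and links with equivalent cluster categories differ by Conway mutations.*

**Proof.** Proposition 5.1 and Lemma 2.1 show that (a) implies (b). Derived equivalent algebras have equivalent cluster categories [AO1, Section 7], so (b) implies (a).

Two fibred links are isotopic exactly when their open books are isomorphic. Hence Theorem 4.3, applied to the bricks of $\Sigma_{\beta'}$, and Proposition 3.3 give the equivalence of (b) and (c). $\square$

Lemma 2.3 lists the finitely many variants, and isotopy of links is decidable [Ma]. So all three conditions are decidable.

**Corollary 5.3.** *Suppose that $L(\beta)$ is the closure of a positive braid containing a full twist, or of a word containing $(\sigma_1\cdots\sigma_{n-1})^3$ as a subword. Then $\mathcal C_\beta\simeq\mathcal C_{\beta'}$ if and only if $L(\beta)$ and $L(\beta')$ are isotopic.*

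**Proof.** By Theorem 5.2, we may replace $\beta$ by any prime word with the same closure. For $n\ge3$, the full twist is $(\sigma_1\cdots\sigma_{n-1})^n$, and Lemma 2.3 applies. For $n=2$ there is nothing to glue, so there is only one variant. $\square$

**Corollary 5.4.** *If $Q_\beta$ and $Q_{\beta'}$ are mutation equivalent, then $L(\beta')$ is a variant of $\beta$.*

**Proof.** Rigid potentials remain rigid and $2$-acyclic under mutation [DWZ], and the cluster category is preserved [KY]. So it suffices to show that two rigid potentials on $Q_{\beta'}$ are right equivalent.

Work modulo paths of length at least $r$. Rigidity says that the orbit of each potential under right equivalences has full tangent space. Both orbits are thus open in an affine space, and they coincide. As $r$ varies, the sets of equivalences between the two potentials form an inverse system of cosets of algebraic groups. Its images stabilize, so its limit is non-empty. $\square$

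We now give the applications to derived equivalence. Let $N$ be a connected linear Nakayama algebra, that is, an admissible quotient of the path algebra of a linearly oriented quiver of type $A_\mu$. Number its indecomposable projectives so that
$$\operatorname{Hom}(P_v,P_w)\ne0\iff v\le w\le f(v).$$
Here $f$ is non-decreasing, and $f(v)>v$ for $v<\mu$.

Divide $\{1,\dots,\mu\}$ into consecutive intervals $I_1,\dots,I_{n-1}$ such that, for $v\in I_t$,
$$f(v)\ge\max I_t,\qquad f(v)\in I_t\cup I_{t+1}.$$
For instance, let an interval which starts at $v$ end at $f(v)$.

Form a word $\gamma$ with one letter $\sigma_t$ for each $v\in I_t$, arranged by two rules:

- the letters of one interval occur in decreasing order of $v$;
- a letter $v\in I_t$ precedes a letter $w\in I_{t+1}$ exactly when $w\le f(v)$.

The rules are consistent because $f$ is non-decreasing. Put
$$\beta(N)=\sigma_1\sigma_2\cdots\sigma_{n-1}\,\gamma.$$
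This word is prime, and every prime word of this form arises from some $N$. For example, $\mathbb CA_4/\mathrm{rad}^3$ gives $\sigma_1\sigma_2\sigma_1^2\sigma_2\sigma_1$, whose closure is $T(3,3)$ and whose quiver has type $D_4$.

**Theorem 5.5.** *The algebra $N$ is derived equivalent to $A_{\beta(N)}$. Consequently, two connected linear Nakayama algebras $N,N'$ are derived equivalent if and only if $L(\beta(N'))$ is isotopic to a variant of $\beta(N)$.*

**Proof.** For $v\in I_t$, let $x_v$ be the chord from the initial letter $\sigma_t$ to the letter $v$. By (1), $h_t$ is the product of the $\tau_{x_v}$ for $v\in I_t$, in increasing order of $v$. So $x=(x_1,\dots,x_\mu)$ is a curve basis with the open book of $L(\beta(N))$. By Theorem 4.3, $\mathcal D(x)\simeq D^b(A_{\beta(N)})$.

For $v<w$, the construction gives $i(x_v,x_w)=1$ if $w\le f(v)$, and $i(x_v,x_w)=0$ otherwise. Let $u<v<w\le f(u)$. We show that the composite $x_u\to x_v\to x_w$ is non-zero.

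If $u,v$ lie in one interval, then $L_{x_u}x_v$ has the chord $uv$ as its curve. This chord misses $x_w$, so $\operatorname{Hom}^*(L_{x_u}x_v,x_w)=0$, and the composite is non-zero. Otherwise $v,w$ lie in one interval. Then $L_{x_v}x_w$ has the curve $vw$, which misses $x_u$, and we conclude in the same way.

Shift the objects so that the maps $x_v\to x_{v+1}$ have degree zero. All morphisms then have degree zero, so the higher products vanish. Thus $\mathcal A(x)$ is the category of the projectives $P_v$, and $\mathcal D(x)\simeq D^b(N)$. The last assertion follows from Theorem 5.2. $\square$

**Example 5.6.** Some linear Nakayama algebras are not derived equivalent to their opposites. Coxeter polynomials and Hochschild cohomology groups cannot detect this.

For large $k$, the braid
$$b=(\sigma_1\sigma_2)^{3k}\sigma_1^2\sigma_2^{-1}\sigma_1\sigma_2^{-2}$$
has a positive word beginning with $(\sigma_1\sigma_2)^3$. This word is $\beta(N)$ for some $N$. Reversing both the orientation of the surface and the order of a curve basis gives the opposite category and the reversed link. By Theorem 4.3 and Lemma 2.3, it suffices to show that the closure of $b$ is not invertible.

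In $PSL_2(\mathbb Z)$, the braid $b$ and its reverse give the distinct cyclic words $R^2LRL^2$ and $R^2L^2RL$. So they are not conjugate. The closure has braid index three [FW]. By [BM], it has a unique conjugacy class of $3$-braids unless $b$ is conjugate to some $\sigma_1^p\sigma_2^q\sigma_1^r\sigma_2^{\pm1}$. The rotation number is bounded on such words, whereas that of $b$ grows with $k$. This proves the assertion.

Finally, let $\lambda$ be a non-empty Young diagram, regarded as an order ideal of $\mathbb N^2$, with column heights $c_1\ge\dots\ge c_l$. Put $c_0=c_1$ and
$$\beta(\lambda)=\prod_{s=0}^{l}(\sigma_{c_s}\cdots\sigma_2\sigma_1).$$
The reverses of these words define the $T$-links of Birman and Kofman, which are the Lorenz links [BK].

**Corollary 5.7.** *The incidence algebras of two Young diagrams $\lambda,\lambda'$ are derived equivalent if and only if the links $L(\beta(\lambda))$ and $L(\beta(\lambda'))$ are isotopic.*

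**Proof.** The bricks of $\beta(\lambda)$ are the cells $(i,s)$ of $\lambda$. The non-cut arrows are $(i,s)\to(i,s+1)$ and $(i,s)\to(i+1,s)$, and there is one cut arrow across each square. After rescaling, $A_{\beta(\lambda)}$ is the incidence algebra of $\lambda$.

Lorenz links are closures of positive braids containing a full twist [BW], and so are their reverses. Now apply Theorem 5.2 and Corollary 5.3. $\square$
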